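\documentclass[11pt,leqno,twoside]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsfonts,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
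\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\git}{/\!\!/}

\title[A scaling inequality for quasi-projective groups]{A scaling inequality for character varieties of quasi-projective groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the fundamental group of a smooth complex quasi-projective variety. We prove that if a semisimple representation $\rho$ of rank $N$ has $d$ moduli, then $\rho^{\oplus n}$ has at least $n^2(d-CN)$ moduli, where $C$ depends only on $G$. We also construct a finitely presented group for which the loss is at least of order $N^2/(\log N)^2$. The inequality is therefore an obstruction in Serre's problem. It holds because, up to $O(N)$, the dimension of every component of the character variety is accounted for by maps from spectral varieties to curves.
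\end{abstract}

\maketitle

\section{Introduction}
\subsection{Serre's problem}
Serre's problem asks which groups are \emph{quasi-projective}, that is, isomorphic to $\pi_1(X)$ for a connected smooth complex quasi-projective variety $X$. Most of the known necessary conditions come from representations. Morgan's theorem \cite{Mor} constrains the unipotent ones. Goldman--Millson \cite{GM} and Kapovich--Millson \cite{KM} constrain the singularities of representation varieties.

A second source of conditions is the principle that large families of local systems come from curves. In rank one, this is the structure theorem of Beauville \cite{Bea} and Arapura \cite{Ara} for degree one jump loci. It underlies the classification of quasi-projective right-angled Artin groups by Dimca, Papadima and Suciu \cite{DPS}, and of their weighted versions by Liu and Xu \cite{LX}. In rank two, Simpson \cite{Sim91} and Corlette--Simpson \cite{CS} showed that a non-rigid Zariski dense representation into $\mathrm{SL}_2(\C)$, quasi-unipotent at infinity, factors through an orbifold curve.

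In higher rank the literal principle is false \cite{Sim93}. We prove a quantitative form of it which holds in all ranks at once, and we derive from it a condition that involves only the group.

\subsection{Character varieties}
\begin{definition}
For a finitely generated group $G$, the \emph{character variety} of rank $N$ is the affine variety
\[
\X_N(G)=\Hom(G,\GL_N(\C))\git\GL_N(\C).
\]
Its points are the isomorphism classes of semisimple representations. We write $\dim_\rho\X_N(G)$ for the largest dimension of an irreducible component through $\rho$, and $n\rho$ for $\rho^{\oplus n}$.
\end{definition}

\begin{example}\label{ex:basic}
For the free group $\F_r$ with $r\geq 2$, the variety $\X_N$ is irreducible of dimension $(r-1)N^2+1$. For the group of a compact curve of genus $g\geq2$, it is irreducible of dimension $(2g-2)N^2+2$. In both cases, replacing $\rho$ by $n\rho$ multiplies the number of moduli by roughly $n^2$, as if each parameter had become an $n\times n$ matrix.

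In contrast, $\X_N(\Z^r)$ is the $N$-th symmetric power of $(\C^*)^r$. Its dimension $rN$ is multiplied only by $n$.
\end{example}

\subsection{Main results}
The main theorem says that, for a quasi-projective group, all but $O(N)$ of the moduli of any representation behave as they do on a curve.

\begin{theorem}\label{thm:main}
Let $G$ be a quasi-projective group. There is a constant $C$ such that, for all $N,n\geq 1$ and all $\rho\in\X_N(G)$,
\[
\dim_{n\rho}\X_{nN}(G)\ \geq\ n^2\bigl(\dim_\rho\X_N(G)-CN\bigr).
\]
\end{theorem}

There is no hypothesis on the image of $\rho$ or on its monodromy at infinity. The group $\Z^r$ shows that a linear error term is needed. For any finitely generated group, the inequality holds trivially with an error $CN^2$ in place of $CN$. For finitely presented groups in general, little more is true.

\begin{theorem}\label{thm:example}
There are a finitely presented group $H$, a constant $c>0$, and irreducible representations $\rho$ of $H$ of arbitrarily large rank $N$ such that
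\[
\dim_{2\rho}\X_{2N}(H)\ \leq\ 4\dim_\rho\X_N(H)-c\,\frac{N^2}{(\log N)^2}.
\]
In particular, $H$ is not quasi-projective.
\end{theorem}

Theorem~\ref{thm:main} rests on a geometric statement. By the Lefschetz theorem \cite{GoMa}, every quasi-projective group is the fundamental group of a smooth quasi-projective surface $X$. A semisimple representation that is quasi-unipotent at infinity has a \emph{spectral variety}, which is a branched cover of a compactification of $X$. A \emph{pencil} on it is a map onto a possibly reducible curve; see Section~\ref{sec:spectral} for the definitions.

\begin{theorem}\label{thm:pencil}
Let $X$ be a smooth quasi-projective surface with a fixed simple normal crossing compactification. There is a constant $C_0$ with the following property. If $Z$ is an irreducible component of $\X_N(\pi_1X)$ and $\dim Z>C_0N$, then $Z$ contains a Zariski dense set of quasi-unipotent representations whose spectral variety has a pencil of genus $g$ with
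\[
2g\ \geq\ \dim Z-C_0N .
\]
\end{theorem}

Applying Theorem~\ref{thm:main} to components of maximal dimension gives an asymptotic formula.

\begin{corollary}\label{cor:growth}
For a quasi-projective group $G$, the limit $\gamma=\lim_{N\to\infty}N^{-2}\dim\X_N(G)$ exists, and $\dim\X_N(G)\leq\gamma N^2+CN$ for every $N$.
\end{corollary}

Rapinchuk \cite{Rap} asked whether $\dim\X_N(G)$ can grow at a rate strictly between linear and quadratic. The case $\gamma=0$ of the corollary excludes this for quasi-projective groups.

\subsection{Outline of the proof and comparison with earlier work}
By non-abelian Hodge theory, a component of dimension $d$ gives a family of spectral varieties of dimension at least $d/2-O(N)$. These are Lagrangian surfaces, so the tangent vectors to the family are holomorphic $1$-forms. We then argue in three steps.
\begin{enumerate}
\item[Step 1.] The wedge products of these forms span a space of dimension $O(N^2)$. The Hodge index theorem then gives a subspace of codimension $O(N)$ on which all wedge products vanish.
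\item[Step 2.] This subspace defines maps to curves. We descend them to the singular, possibly reducible, spectral variety.
\item[Step 3.] We twist the Higgs bundle by local systems of rank $n$ on the curves. This produces the required deformations of $n\rho$.
\end{enumerate}

Applying the Castelnuovo--de Franchis theorem on a spectral cover goes back to Simpson \cite{Sim91}. Zuo \cite{Zuo} developed this method to factor non-rigid representations through varieties whose dimension is bounded in terms of the rank. Those results bound the dimension of the base, whereas we count the moduli, uniformly in the rank. The twisting in Step 3 is a form of Hitchin's abelianization \cite{Hit}, and the Lagrangian description of spectral varieties is in Donagi--Markman \cite{DM}.

The uniformity comes from Step 1. The classical Castelnuovo--de Franchis inequality and its extension in \cite{PP} are linear in the number of $1$-forms, and would give only the trivial error $O(N^2)$. We need a quadratic inequality, for which we include a proof. Theorem~\ref{thm:example} encodes equations in a group presentation, in the spirit of \cite{KM}, but a single presentation must serve for all ranks.

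\subsection{Organization}
Section~\ref{sec:pre} states the results we use on character varieties and Higgs bundles, and defines spectral varieties. Section~\ref{sec:proof} carries out the three steps and deduces Theorem~\ref{thm:main}, Theorem~\ref{thm:pencil} and Corollary~\ref{cor:growth}. Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

\section{Preliminaries}\label{sec:pre}

Fix a connected smooth projective surface $\bar X$ and a simple normal crossing divisor $D=D_1+\dots+D_s$, possibly empty. Put
\[
X=\bar X\setminus D,\qquad G=\pi_1(X),\qquad \Omega=\Omega^1_{\bar X}(\log D).
\]

\subsection{Character varieties}
Direct sum is a morphism $\X_N\times\X_{N'}\to\X_{N+N'}$ with finite fibers. Hence
\begin{equation}\label{eq:super}
\dim_{\rho\oplus\rho'}\X_{N+N'}\geq\dim_\rho\X_N+\dim_{\rho'}\X_{N'} .
\end{equation}
Since $\rho\mapsto n\rho$ is a morphism, the function $\rho\mapsto\dim_{n\rho}\X_{nN}$ is upper semicontinuous in the Zariski topology.

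Let $\X_N^{(m)}\subseteq\X_N(G)$ be the closed subset where all eigenvalues of the meridians of $D_1,\dots,D_s$ are $m$-th roots of unity. The points of $\bigcup_m\X_N^{(m)}$ are called \emph{quasi-unipotent}.

\begin{theorem}[{Esnault--Kerz \cite[Theorem 1.3]{EK}}]\label{thm:EK}
The quasi-unipotent points are Zariski dense in $\X_N(G)$.
\end{theorem}

\subsection{Higgs bundles}
Let $\bar Y$ be a polarized connected smooth projective variety, $\Delta$ a simple normal crossing divisor, and $Y=\bar Y\setminus\Delta$. Every semisimple representation $\rho$ of $\pi_1(Y)$ has a tame purely imaginary pluriharmonic metric, and so determines a Higgs bundle $(E_\rho,\theta_\rho)$ on $Y$. This construction commutes with direct sums and with pull-back by morphisms \cite{Moc}.

Let $\X_N^{\unip}(Y)\subseteq\X_N(\pi_1Y)$ be the locus where the meridians of $\Delta$ are unipotent. Let $\cM_N(Y)$ be the moduli space of semistable logarithmic Higgs bundles of rank $N$ on $(\bar Y,\Delta)$ with nilpotent residues and vanishing rational Chern classes. It is a quasi-projective variety, constructed by geometric invariant theory, whose points are the polystable objects. The \emph{Hitchin map} $h$ sends $(E,\theta)$ to $\det(t-\theta)$.

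\begin{theorem}\label{thm:NAH}
The Hitchin map on $\cM_N(Y)$ is proper. For $\rho\in\X_N^{\unip}(Y)$, the Higgs bundle $(E_\rho,\theta_\rho)$ extends canonically to a polystable logarithmic Higgs bundle, which is stable if $\rho$ is irreducible. This defines a homeomorphism $\X_N^{\unip}(Y)\to\cM_N(Y)$ in the classical topology, compatible with direct sums.
\end{theorem}

For $\Delta=\emptyset$ this is due to Simpson \cite{Sim94}. In general, Bakker, Brunebarbe and Tsimerman \cite{BBT} construct the bijection from the work of Simpson and Mochizuki, and prove that it is a homeomorphism for curves. Tran \cite{Tra} proves this in every dimension; for properness see \cite[Proposition 3]{Tra}.

\begin{lemma}\label{lem:half}
The homeomorphism of Theorem~\ref{thm:NAH} matches the irreducible components of the two spaces and preserves their dimensions. On a component $Z$, every fiber of $h$ has dimension at most $\frac12\dim Z$.
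\end{lemma}
\begin{proof}
In a complex variety, consider the open set of points that have a topological manifold as a neighborhood. There the singular locus has real codimension at least two, so removing it disconnects nothing. The irreducible components are therefore the closures of the connected components of this set. This proves the first claim.

An irreducible component $F$ of a fiber of $h|_Z$ is a projective subvariety of a quasi-projective variety. So its class in $H_{2\dim F}(Z,\mathbb Q)$ is nonzero. But $Z$ is homeomorphic to an affine variety, and thus has no homology in degrees above $\dim Z$ \cite{GoMa}.
\end{proof}

The next lemma reduces quasi-unipotent monodromy to unipotent monodromy.

\begin{lemma}\label{lem:cover}
For every $m\geq1$ there are a pair $(\bar Y,\Delta)$ as above and a surjective morphism $u\colon\bar Y\to\bar X$, with $\Delta=u^{-1}(D)$, such that:
\begin{enumerate}[label=(\roman*)]
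\item for every $N$, pull-back identifies $\X_N^{(m)}$ with a union of connected components of $\X_N^{\unip}(Y)$;
\item the map $u^*\Omega\to\Omega^1_{\bar Y}(\log\Delta)$ is injective, and its image is a subbundle at the generic points of $\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a Kawamata cover $\bar X'\to\bar X$ \cite[Theorem 1-1-1]{KMM}. It is a smooth Galois cover, with group $\Gamma$ say, given locally by extracting $m$-th roots of the equations of the components of a simple normal crossing divisor containing $D$. Take a simply connected smooth projective variety $P$ with a free action of $\Gamma$ \cite{Ser}, and set $\bar Y=(\bar X'\times P)/\Gamma$. The local form of the cover gives (ii). It also shows that the meridians of $\Delta$ map to the $m$-th powers of the meridians of $D$.

Let $X'$ be the preimage of $X$. The group $\pi_1(Y)$ acts properly on the universal cover of $X'$, with quotient $X$. By Armstrong's theorem \cite{Arm}, the map $\pi_1(Y)\to G$ is onto, and its kernel is generated by the point stabilizers, which are finite. The trace of an element of finite order is locally constant on a character variety, and it equals $N$ exactly when the element acts trivially. This gives (i).
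\end{proof}

\subsection{Spectral varieties}\label{sec:spectral}
The variety $Y$ depends on $m$, so we place all spectral varieties over $\bar X$. Let $\pi\colon M\to\bar X$ be the total space of $\Omega$, with residue functions $\res_i\colon\pi^{-1}(D_i)\to\C$. Put $\cF=\Omega^1_M(\log\pi^{-1}D)$. The tautological $1$-form $\lambda$ is a section of $\cF$, and $\sigma=d\lambda$ is an everywhere nondegenerate section of $\bigwedge^2\cF$.

\begin{definition}
A \emph{spectral surface} is an irreducible projective surface $L\subset M$ such that $\res_i$ vanishes on $L\cap\pi^{-1}(D_i)$ for every $i$. Its \emph{degree} is the degree of the finite map $L\to\bar X$.
\end{definition}

\begin{remark}\label{rem:lagrangian}
Let $f\colon S\to L$ be a resolution of a spectral surface. Locally, the polar part of $\lambda$ is a sum of terms $\xi_i\,dx_i/x_i$, and $f^*\xi_i$ vanishes wherever $f^*x_i$ does. So $f^*\lambda$ is holomorphic. Since $S$ is projective, $f^*\lambda$ is closed, that is, $f^*\sigma=0$. The same local argument shows that $\lambda$, and hence $\sigma$, pulls back to a holomorphic form on a smooth family of such resolutions.
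\end{remark}

Let $\rho\in\X_N^{(m)}$, and let $(E,\theta)$ be the corresponding point of $\cM_N(Y)$, with $Y$ as in Lemma~\ref{lem:cover}. On $Y$ we have $\theta=u^*\theta_\rho$. By Lemma~\ref{lem:cover}(ii) and Hartogs' theorem,
\begin{equation}\label{eq:theta}
\theta\in H^0(\bar Y,\End(E)\otimes u^*\Omega).
\end{equation}
Thus the coefficients of $P_\rho=\det(t-\theta_\rho)$ are bounded in local frames of $\Omega$, and they extend over $D$. We regard $P_\rho$ as a point of
\[
\cA_N=\bigoplus_{k=1}^N H^0(\bar X,\Sym^k\Omega).
\]
We have $h(E,\theta)=u^*P_\rho$, and $u^*$ is linear and injective on $\cA_N$.

Since $\theta\wedge\theta=0$, the polynomial $P_\rho(x)$ is a product of $N$ factors $t-\xi$ with $\xi\in\pi^{-1}(x)$, for every $x\in\bar X$. The set $L_\rho\subset M$ of all these roots is the \emph{spectral variety} of $\rho$. It is finite over $\bar X$. By continuity of the roots, each of its components dominates $\bar X$. The residues of $\theta$ are nilpotent, so these components are spectral surfaces. Their degrees add up to at most $N$.

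\begin{definition}
A \emph{pencil} on a spectral variety $L$ is a continuous surjection $L\to B$ onto a connected reduced projective curve, whose composition with a resolution of $L$ is a morphism. Its \emph{genus} is the sum of the genera of the components of the normalization of $B$.
\end{definition}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Step 1}
A space of holomorphic $1$-forms on a connected smooth projective surface is \emph{isotropic} if the wedge product of any two of its elements is zero. Two isotropic spaces that meet nontrivially have isotropic sum. By the Castelnuovo--de Franchis theorem \cite[IV.5]{BHPV}, an isotropic space of dimension at least two is pulled back by a morphism onto a smooth curve.

The following lemma combines the Hodge index theorem with the method of Kempf and Ness \cite{KN}.

\begin{lemma}\label{lem:CdF}
Let $S$ be a connected smooth projective surface and $W\subseteq H^0(S,\Omega^1_S)$ a subspace. Suppose that the forms $\omega\wedge\omega'$, for $\omega,\omega'\in W$, span a space of dimension $r$. Then $W$ has an isotropic subspace of codimension at most $2\sqrt r$.
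\end{lemma}
\begin{proof}
Let $U\subseteq W$ be isotropic of maximal dimension. If $\dim U>\frac12\dim W$, replace $W$ by $U'\oplus U''$, where $U''$ is a complement of $U$ and $U'\subseteq U$ has the same dimension as $U''$. An isotropic subspace of $U'\oplus U''$ of dimension greater than $\dim U'$ would meet $U'$. By maximality it would lie in $U$, hence in $U'$, which is absurd. So it suffices to prove that $q^2\leq4r$ whenever $W$ has dimension $q>0$ and has no isotropic subspace of dimension greater than $q/2$.

We first check that the wedge product $\bigwedge^2W\to H^0(S,K_S)$ is semistable under $\mathrm{SL}(W)$. If not, the Hilbert--Mumford criterion gives a basis $e_1,\dots,e_q$ and integers $a_1\geq\dots\geq a_q$ with sum zero, such that $e_i\wedge e_j=0$ whenever $a_i+a_j\geq0$. Some $i\leq(q+1)/2$ satisfies $a_i+a_{q+1-i}\geq0$. Then $e_1\wedge e_j=0$ for all $j\leq q+1-i$. These $e_j$ span an isotropic subspace of dimension greater than $q/2$, a contradiction.

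For a basis $\omega_1,\dots,\omega_q$ of $W$, put
\[
\alpha(\omega)=\sqrt{-1}\,\omega\wedge\bar\omega,\qquad
\Theta=\sum_i\alpha(\omega_i),\qquad
\Theta^2=\int_S\Theta\wedge\Theta=\sum_{i,j}\|\omega_i\wedge\omega_j\|^2,
\]
where $\|\eta\|^2=\int_S\eta\wedge\bar\eta$. Give $W$ the Hermitian metric for which the basis is orthonormal. The form $\Theta$ depends only on this metric. By semistability, $\log\Theta^2$ is bounded below on the complete Riemannian manifold of metrics with a fixed determinant. So there are metrics at which its gradient is arbitrarily small. The derivative of $\log \Theta^2$ along $\omega_i\mapsto e^{\tau b_i}\omega_i$, with $\sum b_i=0$, is $4\sum_i b_i\,\alpha(\omega_i)\cdot\Theta/\Theta^2$. Given $\epsilon>0$, we can therefore choose the metric so that
\[
0\leq a(\omega):=\frac{\alpha(\omega)\cdot\Theta}{\Theta^2}\leq\frac{1+\epsilon}{q}
\qquad\text{for every unit vector }\omega\in W .
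\]

The class $\alpha(\omega)-a(\omega)\Theta$ is orthogonal to $\Theta$ and has square $-a(\omega)^2\Theta^2$, because $\alpha(\omega)^2=0$. The intersection form is negative definite on the real $(1,1)$-classes orthogonal to $\Theta$. For unit vectors $\omega,\omega'$, the Cauchy--Schwarz inequality thus gives
\begin{equation}\label{eq:hodge}
\|\omega\wedge\omega'\|^2=\alpha(\omega)\cdot\alpha(\omega')\leq2a(\omega)a(\omega')\Theta^2\leq\frac{2(1+\epsilon)^2}{q^2}\,\Theta^2 .
\end{equation}

Let $\eta_1,\dots,\eta_r$ be an orthonormal basis of the span of the wedge products. At a point $x\in S$, choose an orthonormal basis of $W$ all of whose members vanish at $x$, except possibly two, $\omega$ and $\omega'$. Expanding $\omega\wedge\omega'$ in the $\eta_k$ and using \eqref{eq:hodge}, we find at $x$ that
\[
\Theta\wedge\Theta=2\,(\omega\wedge\omega')\wedge\overline{(\omega\wedge\omega')}
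\leq2\|\omega\wedge\omega'\|^2\sum_k\eta_k\wedge\bar\eta_k
\leq\frac{4(1+\epsilon)^2\Theta^2}{q^2}\sum_k\eta_k\wedge\bar\eta_k .
\]
Integrating over $S$ yields $q^2\leq4(1+\epsilon)^2r$. Now let $\epsilon\to0$.
\end{proof}

Next we bound $r$ on a spectral surface, with no assumption on its singularities. For a resolution $f\colon S\to L$, let $Q$ be the image of $f^*\cF$ in the sheaf of rational $1$-forms on $S$.

\begin{lemma}\label{lem:wedge}
There is a constant $C_1$, depending only on $(\bar X,D)$, with the following property. If $L$ is a spectral surface of degree $e$, then the forms $\omega\wedge\omega'$, for $\omega,\omega'\in H^0(S,Q)$, span a space of dimension at most $C_1e^2$.
\end{lemma}
\begin{proof}
Since $\pi$ is affine, there is a divisor $A_0$ on $\bar X$ such that $\cF(\pi^*A_0)$ is globally generated. Fix a very ample divisor $A$ such that $A-A_0$ and $A-D$ are very ample and $\Omega^\vee(A)$ is globally generated. The sections of $\cO(A)$ and $\Omega^\vee(A)$ embed $M$ in a projective space, with hyperplane class $\pi^*A$. In this embedding $L$ has degree $\delta=eA^2$. We also write $A$ for its pull-backs.

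Let $Q_0\subseteq Q$ be the image of $f^*\Omega^1_M$. After blowing up $S$, we may assume that $Q$ and $Q_0$ are locally free of rank two. The bundle $\cE=Q(A)$ is globally generated, and $\det\cE$ is globally generated and big. A nondegenerate surface in $\mathbb P^k$ has degree at least $k-1$, so
\[
h^0(\det Q)\leq h^0(\det\cE)\leq c_1(\cE)^2+2 .
\]
The wedge products are sections of $\det Q$, so it suffices to bound $c_1(\cE)^2$. Write $s_2=c_1^2-c_2$. Then $c_1^2=2s_2-2\ch_2$, and we estimate the two terms separately.

By Remark~\ref{rem:lagrangian}, $Q^\vee$ is a Lagrangian subbundle of $f^*\cF^\vee$, so the quotient is isomorphic to $Q$. Also, $\cF$ is an extension of $\pi^*\Omega^\vee$ by $\pi^*\Omega$. Comparing Chern characters gives $\ch_2(Q)=e\,\ch_2(\Omega)$. Hence
\begin{equation}\label{eq:ch2}
\ch_2(\cE)=\ch_2(Q)+c_1(\cE)\cdot A-\delta\geq e\,\ch_2(\Omega)-\delta .
\end{equation}

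For a globally generated bundle $\cV$ of rank two on $S$, the number $s_2(\cV)$ is the top self-intersection of $\cO(1)$ on $\mathbb P(\cV)$. It equals $\lim_k 6h^0(\Sym^k\cV)/k^3$, so it is monotone under inclusions of such bundles. The bundle $Q_0(2A)$ is generated by the sections $x_i\,dx_j-x_j\,dx_i$, where the $x_i$ are the homogeneous coordinates. Since $Q\subseteq Q_0(D)$, the bundle $\cE$ embeds in $Q_0(2A)$. Thus $s_2(\cE)\leq s_2(Q_0(2A))$.

Blow up $L\times L$ along the diagonal. Let $J$ be the exceptional Cartier divisor, and let $A'$ be the sum of the pull-backs of $A$ from the two factors. The divisor $\Xi=A'-J$ is generated by the minors $x_iy_j-x_jy_i$, so it is nef. One component of $J$ is the closure of the projectivized tangent bundle of the smooth locus of $L$. On it, the minors define the same rational map as the sections $x_i\,dx_j-x_j\,dx_i$ define on $\mathbb P(Q_0)$. Since $A'$ and $\Xi$ are nef, we obtain
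\[
s_2(Q_0(2A))\leq J\cdot\Xi^3\leq J\cdot\sum_{i=0}^3(A')^i\,\Xi^{3-i}=(A')^4-\Xi^4\leq(A')^4=6\delta^2 .
\]
With \eqref{eq:ch2}, this gives $c_1(\cE)^2\leq12\delta^2+2\delta-2e\,\ch_2(\Omega)$.
\end{proof}

\subsection{Step 2}
We now apply these estimates to the tangent space of a family of spectral varieties. Put $C_2=2\sqrt{C_1}+2$.

\begin{proposition}\label{prop:family}
Let $\cH\subseteq\cA_N$ be an irreducible subvariety all of whose points have the form $P_\rho$, and suppose that $\dim\cH>C_2N$. Then the spectral variety of a general point of $\cH$ has a pencil of genus at least $\dim\cH-C_2N$.
\end{proposition}
\begin{proof}
The roots of the polynomials in $\cH$ form a closed subset of $M\times\cH$, finite over $\bar X\times\cH$. We use resolution of singularities and generic smoothness. They give a smooth variety $T$, a dominant \'etale map $T\to\cH$, a smooth projective family $\cS\to T$, and a morphism $f\colon\cS\to M$ such that:
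\begin{itemize}
\item on each fiber, $f$ is a resolution of the corresponding spectral variety;
\item the preimage of $D$ in $\cS$ is a relative normal crossing divisor;
\item some resolution $\cR$ of $(\cS\times_{M\times T}\cS)_{\mathrm{red}}$ is smooth over $T$.
\end{itemize}
Here $\cS$ and $\cR$ may be disconnected, and $\cR$ need not be equidimensional. Fix a point of $T$, with tangent space $W$ and spectral variety $L$. Let $S=\bigsqcup_jS_j$ and $R$ be the fibers of $\cS$ and $\cR$, with projections $p_1,p_2\colon R\to S$. Then $R$ maps onto $S\times_LS$. If $e_j$ is the degree of $f(S_j)$, then $\sum e_j\leq N$.

\medskip
\noindent Step A. \emph{Tangent vectors give $1$-forms.}
For $v\in W$, choose local lifts $\tilde v$ to $\cS$, and define
\[
\omega_v=(\iota_{\tilde v}f^*\sigma)|_S .
\]
By Remark~\ref{rem:lagrangian}, $f^*\sigma$ is holomorphic and restricts to zero on $S$. So $\omega_v$ is independent of the lifts, and is a holomorphic $1$-form on $S$. It has three further properties.

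First, the lifts can be chosen tangent to the preimage of $D$. Then $\tilde v$ pairs regularly with $f^*\cF$, so $\omega_v|_{S_j}$ is a section of $Q$.

Second, we have
\begin{equation}\label{eq:descent}
p_1^*\omega_v=p_2^*\omega_v .
\end{equation}
Indeed, $fp_1=fp_2$ on $\cR$, and both sides are obtained by contracting the pull-back of $\sigma$ with a lift of $v$ to $\cR$.

Third, $v\mapsto\omega_v$ is injective. Near a general point of $X$, the sheets of the family are the graphs of $1$-forms $\lambda_a$, which depend holomorphically on the point of $T$. On the $a$-th sheet we have $\omega_v=\partial_v\lambda_a$. If all these forms vanish, so does the derivative of the polynomial $\prod_a(t-\lambda_a)^{m_a}\in\cH$. Since $T\to\cH$ is \'etale, $v=0$.

We identify $W$ with its image. By Lemmas~\ref{lem:CdF} and~\ref{lem:wedge}, the space $W|_{S_j}$ has an isotropic subspace $U_j$ of codimension at most $2\sqrt{C_1}\,e_j+1$, which is either zero or of dimension at least two. Therefore
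\[
W_0=\{\omega\in W\mid\omega|_{S_j}\in U_j\text{ for all }j\}
\]
has dimension at least $\dim\cH-(C_2-1)N$.

\medskip
\noindent Step B. \emph{Construction of the curves.}
If $U_j\neq0$, it is pulled back by a morphism from $S_j$ onto a smooth curve. Let $\mathbf J$ be the product of the Jacobians of these curves. Define $a\colon S\to\mathbf J$ on $S_j$ by the Abel--Jacobi map to the $j$-th factor if $U_j\neq0$, and by zero otherwise. Let $\mathbf A$ be the quotient of $\mathbf J$ by the smallest abelian subvariety modulo which $ap_1-ap_2$ is locally constant on $R$. Write $\psi\colon S\to\mathbf A$ for the induced map.

Each element of $W_0$ is the pull-back of an invariant form on $\mathbf J$. By \eqref{eq:descent}, that form descends to $\mathbf A$. So $\dim\mathbf A\geq\dim W_0$.

Each $\psi(S_j)$ is a point or an irreducible curve, and these curves generate $\mathbf A$. Choose one representative $\Gamma_i$ from each translation class among them. Discard the representatives that are translates of elliptic subgroups; there are at most $N$ of these. Each remaining $\Gamma_i$ has a finite stabilizer $K_i\subset\mathbf A$. Let $B_i$ be the normalization of $\Gamma_i/K_i\subset\mathbf A/K_i$. Its genus is at least the dimension of the abelian subvariety generated by $\Gamma_i-\Gamma_i$. Hence
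\[
\sum_ig(B_i)\geq\dim\mathbf A-N\geq\dim\cH-C_2N>0 .
\]

\medskip
\noindent Step C. \emph{Descent to $L$.}
Define $\varphi\colon S\to\{*\}\sqcup\bigsqcup_iB_i$ as follows. If $\psi(S_j)=\Gamma_i+c_j$ for a remaining $\Gamma_i$, let $\varphi|_{S_j}$ be the lift to $B_i$ of $\psi-c_j$ modulo $K_i$. Send the other components to $*$.

On a component of $R$, the difference $\psi p_1-\psi p_2$ is constant. Suppose that $\varphi p_1$ is not constant there. Then $p_1$ and $p_2$ land in components $S_j$ and $S_l$ whose images are translates of the same $\Gamma_i$. The maps $\psi p_1-c_j$ and $\psi p_2-c_l$ both have image $\Gamma_i$, so their constant difference lies in $K_i$. Thus $\varphi p_1=\varphi p_2$ on this component.

By symmetry, on every component of $R$ the maps $\varphi p_1$ and $\varphi p_2$ are either equal or both constant. Form a curve $B$ by identifying with $*$ all these constant values, and also one point of each $B_i$. The resulting morphism $S\to B$ is constant on the fibers of the proper surjection $S\to L$. It descends to the required pencil.
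\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
Put $C_0=s+2C_2$. Let $Z^\circ\subseteq Z$ be a nonempty Zariski open subset that meets no other component. By Theorem~\ref{thm:EK}, it contains a point $z\in\X_N^{(m)}$ for some $m$. Let $Z'$ be an irreducible component of $\X_N^{(m)}$ through $z$. Then $Z'\subseteq Z$. Near $z$, the set $\X_N^{(m)}$ is cut out by fixing the $sN$ coefficients of the characteristic polynomials of the meridians. So $\dim Z'\geq\dim Z-sN$.

By Lemmas~\ref{lem:cover} and~\ref{lem:half}, $Z'$ corresponds to an irreducible component of $\cM_N(Y)$. Its image $\cH$ under the Hitchin map is a closed irreducible subvariety of $\cA_N$, with $\dim\cH\geq\frac12\dim Z'>C_2N$. Proposition~\ref{prop:family} applies on a dense open subset of $\cH$. The preimage of that subset is nonempty and open in $Z'$ for the classical topology, so it meets $Z^\circ$. At a point of the intersection, the spectral variety has a pencil of genus $g$ with $2g\geq\dim Z'-2C_2N\geq\dim Z-C_0N$.
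\end{proof}

\subsection{Step 3}
It remains to turn a pencil into deformations. We need the pencil on the spectral variety itself, since the Higgs bundle need not come from a sheaf on its normalization.

\begin{proposition}\label{prop:twist}
Let $\rho\in\X_N(G)$ be irreducible and quasi-unipotent. If $L_\rho$ has a pencil of genus $g\geq1$, then $\dim_{n\rho}\X_{nN}(G)\geq2(g-1)n^2$ for all $n\geq 1$.
\end{proposition}
\begin{proof}
Choose $m$ with $\rho\in\X_N^{(m)}$, and let $(E,\theta)\in\cM_N(Y)$ be the corresponding stable Higgs bundle. By \eqref{eq:theta}, $E$ is the direct image of a coherent sheaf $\cG$ on $M\times_{\bar X}\bar Y$, with support $\Lambda=L_\rho\times_{\bar X}\bar Y$.

Let $L_\rho\to B$ be the pencil, and let $B_i$ be the components of the normalization of $B$. The curve $B$ is homotopy equivalent to a wedge of the $B_i$ and some circles. Filling each $B_i$ with a handlebody gives a continuous map from $B$ to a wedge $\Upsilon$ of $g$ circles. The induced map
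\begin{equation}\label{eq:handle}
H^1(\Upsilon,\C)\longrightarrow\bigoplus_iH^1(B_i,\cO_{B_i})
\end{equation}
is injective. Indeed, a class $a$ from $\Upsilon$ satisfies $a\cup\bar a=0$ on each $B_i$, and no nonzero class of type $(1,0)$ does.

\medskip
\noindent Step A. \emph{The family.}
Let $V=\Mat_n(\C)^g$, and let $\mathfrak o$ be the quotient of $\C[V]$ by a power of the maximal ideal of the origin. Send the $i$-th generator of $\pi_1(\Upsilon)$ to $1+v_i\in\GL_n(\mathfrak o)$, where $v_i$ is the $i$-th coordinate matrix. Pulling back along $\Lambda\to L_\rho\to B\to\Upsilon$ gives a local system $\mathbb L$ of free $\mathfrak o$-modules on $\Lambda$.

Consider the direct image of the analytic sheaf $\cG\otimes_\C\mathbb L$ on $\bar Y$. Since $\Lambda\to\bar Y$ is finite, it is a logarithmic Higgs bundle over $\mathfrak o$ that is analytically locally isomorphic to $(E,\theta)\otimes\mathfrak o^n$. It is algebraic by GAGA. Its residues are nilpotent, and its characteristic polynomial is constant. As $\mathfrak o$ varies, we obtain a formal deformation of $(E,\theta)^{\oplus n}$ over $\C[[V]]$ that lies in one fiber of the Hitchin map. It is equivariant for $\GL_n=\mathrm{Aut}((E,\theta)^{\oplus n})$, which acts on $V$ by conjugation.

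\medskip
\noindent Step B. \emph{The Kodaira--Spencer map is injective.}
This map is $\kappa\otimes\mathrm{id}_{\Mat_n}$, where
\[
\kappa\colon H^1(\Upsilon,\C)\to\Ext^1\bigl((E,\theta),(E,\theta)\bigr)
\]
sends $a$ to the twist of $\cG$ by the unipotent local system of rank two with class $a$. Suppose that $\kappa(a)=0$. Then this self-extension of $\cG$ splits.

For each $i$, choose a connected smooth projective curve $\Gamma$ and a morphism $\Gamma\to\Lambda$ that induces a surjective morphism $\Gamma\to B_i$. Let $\cV$ be the pull-back of $\cG$ to $\Gamma$, modulo torsion. It is a vector bundle of positive rank. The induced self-extension of $\cV$ splits, and its class is $a\cdot\mathrm{id}\in H^1(\Gamma,\End\,\cV)$. Taking the trace shows that $a$ vanishes in $H^1(\Gamma,\cO_\Gamma)$. The map $H^1(B_i,\cO_{B_i})\to H^1(\Gamma,\cO_\Gamma)$ is injective, so \eqref{eq:handle} gives $a=0$.

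\medskip
\noindent Step C. \emph{The dimension count.}
Luna's slice theorem \cite{Lun} gives an affine $\GL_n$-scheme $\Sigma$ with a fixed point $o$, and an \'etale map from $[\Sigma/\GL_n]$ to the moduli stack. This map sends $o$ to $(E,\theta)^{\oplus n}$, identifies the stabilizers, and induces an \'etale map $\Sigma\git\GL_n\to\cM_{nN}(Y)$. Our formal family lifts through the \'etale map of stacks. Since $\GL_n$ is reductive, the lift comes from an equivariant homomorphism
\[
\widehat\cO_{\Sigma,o}\longrightarrow\C[[V]] .
\]
By Step B this homomorphism is surjective. It is therefore surjective on invariants.

It follows that the completed local ring of the Hitchin fiber at $(E,\theta)^{\oplus n}$ surjects onto $\C[[V]]^{\GL_n}$. This last ring has dimension $\dim V\git\GL_n\geq(g-1)n^2$. By Lemma~\ref{lem:half}, some irreducible component of $\X_{nN}^{\unip}(Y)$ through $n\rho$ has dimension at least $2(g-1)n^2$. By Lemma~\ref{lem:cover}(i), that component lies in $\X_{nN}(G)$.
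\end{proof}

\subsection{The inequality and its consequences}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Realize $G$ by a surface $X$, and put $C=C_0+2$. We show by induction on $N$ that, for every irreducible component $Z$ of $\X_N(G)$ and every $\rho\in Z$,
\begin{equation}\label{eq:goal}
\dim_{n\rho}\X_{nN}(G)\geq n^2(\dim Z-CN).
\end{equation}
We may assume that $\dim Z>CN$. By upper semicontinuity, it suffices to prove \eqref{eq:goal} on a Zariski dense subset of $Z$.

Suppose first that $Z$ contains an irreducible representation. Irreducibility is an open condition. So Theorem~\ref{thm:pencil} gives a dense set of irreducible $\rho\in Z$ with a pencil of genus $g$, where $2g\geq\dim Z-C_0N$. For these, \eqref{eq:goal} follows from Proposition~\ref{prop:twist}.

Otherwise, $Z$ is covered by the images of finitely many direct sum maps. It is then the closure of the image of $Z_1\times Z_2$, for some components $Z_i\subseteq\X_{N_i}(G)$ with $N_1+N_2=N$ and $N_i\geq1$. We have $\dim Z=\dim Z_1+\dim Z_2$. On this image, \eqref{eq:goal} follows from the induction hypothesis and \eqref{eq:super}.
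\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
Put $d_N=\dim\X_N(G)$. This sequence is $O(N^2)$, and it is nondecreasing by \eqref{eq:super}. Theorem~\ref{thm:main} gives $d_{nN}\geq n^2(d_N-CN)$. Fix $N$ and take $n=\lfloor N'/N\rfloor$ to obtain
\[
\liminf_{N'\to\infty}\frac{d_{N'}}{(N')^2}\geq\frac{d_N-CN}{N^2}.
\]
Taking the upper limit in $N$ shows that $\gamma$ exists. The same inequality then reads $d_N\leq\gamma N^2+CN$.
\end{proof}

\begin{remark}
The constant $C$ is obtained from a surface realizing $G$, and we do not bound it in terms of a presentation. We also do not prove a matching lower bound $d_N\geq\gamma N^2-O(N)$. Unlike the jump loci arguments in \cite{LX}, the proof is limited to coefficients of characteristic zero.
\end{remark}

\section{Proof of Theorem~\ref{thm:example}}\label{sec:example}

For a matrix $A$ over a ring, let $A^T$ be the transposed array, with the entries themselves unchanged. The identity
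\begin{equation}\label{eq:transpose}
(AB)^T=B^TA^T
\end{equation}
always holds over $\C$, but it is a strong condition over $\Mat_2(\C)$. We encode it, for matrices of arbitrarily large size, in one finite presentation.

\subsection{A bounded system of equations}
Fix $k\geq1$, put $m=2^k$, and write $\C^m=(\C^2)^{\otimes k}$. Let $\varepsilon_{ab}$ be the four matrix units acting on the first tensor factor, and let $\beta$ permute the factors cyclically. For $A\in\Mat_m(\Mat_n(\C))$, set
\[
\Phi(A)=\sum_{a,b}\beta\,\varepsilon_{ab}\,A\,\varepsilon_{ab}\,\beta^{-1}.
\]
This operation transposes one tensor factor and then rotates the factors. So $\Phi^k(A)=A^T$.

Put $\nu=2km$, and write $\C^\nu$ as a sum of copies of $\C^m$ indexed by $\Z/2k$. Let $\beta$ and $\varepsilon_{ab}$ act on each summand. Let $w$ shift the summands cyclically, let $p_j$ project onto the $j$-th summand, and let $\mu$ act on the summands by distinct scalars. Consider the following equations in three unknowns $\mathsf A,\mathsf B,\mathsf C\in\Mat_\nu(\Mat_n(\C))$:
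\begin{equation}\label{eq:system}
\begin{gathered}
\mu\mathsf W=\mathsf W\mu,\qquad
\mathsf W=\sum_{a,b}w\beta\varepsilon_{ab}\,\mathsf W\,\varepsilon_{ab}\beta^{-1}w^{-1}
\qquad(\mathsf W=\mathsf A,\mathsf B,\mathsf C),\\
p_0\mathsf C=p_0\mathsf A\mathsf B,\qquad p_k\mathsf C=p_k\mathsf B\mathsf A .
\end{gathered}
\end{equation}
The first line says that each unknown is block diagonal, with $j$-th block $\Phi^j(W)$, where $W$ is its zeroth block. The second line then says that $C=AB$ and $C^T=B^TA^T$. So the solutions form the variety $\mathcal K_n$ of pairs $A,B\in\Mat_m(\Mat_n(\C))$ that satisfy \eqref{eq:transpose}.

\begin{lemma}\label{lem:cone}
We have $\dim\mathcal K_1=2m^2$ and $\dim\mathcal K_2\leq7m^2$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:transpose} reads $\sum_l(a_{il}b_{lj}-b_{lj}a_{il})=0$ for all $i,j$. For $n=1$ it is vacuous. For $n=2$, take the upper left entry of each equation. This gives $A'B'=0$, where $A'$ has size $m\times2m$ and $B'$ has size $2m\times m$. Up to sign, their entries are the off-diagonal entries of the $a_{il}$ and the $b_{lj}$. The locus where $A'$ has rank $j$ and $A'B'=0$ has codimension
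\[
(m-j)(2m-j)+jm=m^2+(m-j)^2 .
\]
So $\mathcal K_2$ has codimension at least $m^2$ in a space of dimension $8m^2$.
\end{proof}

Every coefficient in \eqref{eq:system} has at most one nonzero entry in each row and each column. Such a matrix is a sum of two invertible monomial matrices. Each equation can therefore be written as
\begin{equation}\label{eq:shape}
\sum_aP_a\mathsf W_aP'_a=0,\qquad\mathsf W_a\in\{\mathsf A,\mathsf B,\mathsf C,\mathsf{AB},\mathsf{BA}\},
\end{equation}
with $P_a$ and $P'_a$ invertible and monomial. Only these coefficients depend on $k$. The number of terms and the symbols $\mathsf W_a$ do not.

\subsection{The group}
Put $N=3\nu=6km$, and view matrices of size $N$ as $3\times3$ block matrices. List the following monomial matrices:
\begin{itemize}
\item the matrix of an $N$-cycle, and the six block permutation matrices;
\item the block matrices $\diag(2,1,1)$ and $\diag(1,1,2)$;
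\item the matrix $\diag(P_a,(P_a')^{-1},1)$, for each term of each equation \eqref{eq:shape}.
\end{itemize}
The length $\ell$ of the list is independent of $k$. Set
\[
H_0=\bigl\langle g_0,\dots,g_\ell\ \big|\ [g_0,\,g_ig_0g_i^{-1}]=1,\ 1\leq i\leq\ell\bigr\rangle .
\]
Let $\rho_0$ send $g_0$ to an invertible diagonal matrix with distinct entries, and $g_1,\dots,g_\ell$ to the listed matrices. Because the list contains an $N$-cycle, $\rho_0$ is irreducible.

\begin{lemma}\label{lem:aux}
The dimension of $\Hom(H_0,\GL_{nN})$ at $n\rho_0$ is at most $n^2N^2+\ell n^2N$.
\end{lemma}
\begin{proof}
Near $n\rho_0$, the eigenvalues of $g_0$ form $N$ clusters, with spectral projectors of rank $n$. The corresponding projectors of $g_ig_0g_i^{-1}$ commute with them, and are close to them after a permutation. Commuting projectors that are close are equal. So $g_i$ permutes the $N$ spectral subspaces of $g_0$ in a prescribed way. Once $g_0$ is chosen, each $g_i$ has at most $n^2N$ parameters.
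\end{proof}

Define $H$ by adding three generators $x_{\mathsf A},x_{\mathsf B},x_{\mathsf C}$ to $H_0$, with two sets of relations. Let $g'$ and $g''$ be the generators sent to $\diag(2,1,1)$ and $\diag(1,1,2)$. The first set is
\[
g'x(g')^{-1}=x^2,\qquad[g'',x]=1\qquad(x=x_{\mathsf A},x_{\mathsf B},x_{\mathsf C}).
\]
Suppose that $H_0$ acts by $n\rho_0$, and that $x$ satisfies these relations and is close to the identity. The eigenvalues of $x$ are close to $1$ and are permuted by squaring, so $x$ is unipotent. Conjugation by $g'$ doubles $\log x$, and conjugation by $g''$ fixes it. Hence $x$ is an elementary block matrix $e_{12}(\mathsf W)$. Conversely, every such matrix satisfies the relations.

Conjugating by block permutations produces the other matrices $e_{ij}(\mathsf W)$. We also have
\begin{gather*}
e_{12}(\mathsf W)e_{12}(\mathsf W')=e_{12}(\mathsf W+\mathsf W'),\qquad
[e_{13}(\mathsf W),e_{32}(\mathsf W')]=e_{12}(\mathsf W\mathsf W'),\\
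\diag(P,(P')^{-1},1)\,e_{12}(\mathsf W)\,\diag(P,(P')^{-1},1)^{-1}=e_{12}(P\mathsf WP').
\end{gather*}
These identities turn each equation \eqref{eq:shape} into a word in the generators, and the word does not depend on $k$. These words are the second set of relators. Thus $H$ is one finitely presented group, independent of $k$.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Extend $\rho_0$ to an irreducible representation $\rho$ of $H$ by sending the three new generators to the identity. By construction, the fiber of
\[
\Hom(H,\GL_{nN})\longrightarrow\Hom(H_0,\GL_{nN})
\]
over $n\rho_0$ is identified, near $n\rho$, with a neighborhood of the origin in $\mathcal K_n$.

For $n=1$, the points of this fiber are irreducible, and they are pairwise non-isomorphic by Schur's lemma. So $\dim_\rho\X_N(H)\geq2m^2$.

For $n=2$, Lemmas~\ref{lem:cone} and~\ref{lem:aux} bound the dimension of $\Hom(H,\GL_{2N})$ at $2\rho$ by $4N^2+4\ell N+7m^2$. Every component of $\X_{2N}(H)$ through $2\rho$ is the image of a component of $\Hom(H,\GL_{2N})$ that contains the closed orbit of $2\rho$. That orbit has dimension $4N^2-4$, so the general orbit in the component has at least this dimension. Hence
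\[
\dim_{2\rho}\X_{2N}(H)\leq7m^2+4\ell N+4\leq4\dim_\rho\X_N(H)-m^2+4\ell N+4 .
\]
Finally, $m=N/(6k)\geq N/(6\log_2N)$, which gives the stated inequality for all large $k$. By Theorem~\ref{thm:main} with $n=2$, the group $H$ is not quasi-projective.
\end{proof}

\end{document}
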